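# The neck of two coalescing viscous spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two equal spherical drops touch at one point and merge under surface tension. The liquid obeys the quasi-steady Stokes equations in three dimensions and is surrounded by vacuum.

We construct a solution that emerges from this singular configuration and is smooth for small positive times. We prove that the radius of its neck is $r(t)\sim\pi^{-1}t\log(1/t)$, which is the law predicted by Eggers, Lister and Stone. We also determine the next two terms of the expansion, the curvature of the meniscus and the shape of the gap.

The proof rests on an exact axisymmetric counterpart of Hopper's planar equation and on higher order energy estimates that stay uniform as the neck shrinks to a point.

## 1 Introduction

When two drops touch, surface tension opens a bridge between them and pulls them into one. Together with pinch-off, this is the basic way in which a free surface changes its topology. For very viscous liquids the merging of two spheres was posed by Frenkel [6] in 1945, as the elementary step in the sintering of a powder.

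In the plane, Hopper [10] found an explicit solution for two equal discs by conformal mapping; see also Richardson [16]. No such solution is known in three dimensions. Eggers, Lister and Stone [4] argued that the flow is driven by a ring of forces at the neck. They took the width $r^3$ of the meniscus from Hopper's solution and concluded that $r\sim\pi^{-1}t\log(1/t)$. This has become the standard description of viscous coalescence, see the survey [5]. Finer descriptions by matched asymptotics are due to Gillow [8] and to Brandão, Eggers, Fontelos and Sprittles [2], who also include inertia. Other heuristic arguments have led to the rates $t^{1/2}$ [6] and $t^{1/3}$ [14].

The classical existence theory in three dimensions [9, 15] starts from a smooth embedded surface, and its existence time depends on that surface. It does not apply to tangent spheres. To our knowledge, neither the existence of a classical solution issuing from the contact nor the growth law has been proved. Here we prove both.

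**The setting:** We normalise the viscosity, the surface tension and the radius of the drops to one. Let $\nu$ be the outer normal of $\Omega_t\subset\mathbb R^3$, $H=\operatorname{div}\nu$ the mean curvature and $V$ the normal velocity. With the symmetric gradient $e(u)$ and the stress $\sigma=2e(u)-pI$, the equations are

$$
\begin{aligned}
\operatorname{div}\sigma&=0,&\operatorname{div}u&=0&&\text{in }\Omega_t,\\
\sigma\nu&=-H\nu,&V&=u\cdot\nu&&\text{on }\partial\Omega_t.
\end{aligned}\tag{1.1}
$$

Rigid motions are removed by requiring $u$ and $\operatorname{curl}u$ to have mean zero. In cylindrical coordinates $(\rho,z)$, the initial set is

$$\Omega_\circ=B_1(e_z)\cup B_1(-e_z).$$

A *symmetric drop* is a smooth bounded domain, invariant under rotations about the $z$-axis and under $z\mapsto-z$, whose boundary is a topological sphere meeting $\{z=0\}$ in a single circle. The radius $r$ of this circle is the *neck radius*. For $0\le a\le\rho$ put

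$$
J_a(\rho)=\frac1\pi\Big[\Big(\rho^2-\frac23a^2\Big)\arccos\frac a\rho+a\sqrt{\rho^2-a^2}\Big],\tag{1.2}
$$

and put $J_a=0$ for $\rho<a$.

**Theorem 1.1.** There are $T>0$ and a smooth solution $(\Omega_t,u,p)_{t\in(0,T]}$ of (1.1), consisting of symmetric drops of volume $|\Omega_\circ|$, such that $\partial\Omega_t\to\partial\Omega_\circ$ as $t\to0$, in the Hausdorff distance and in $C^2$ away from the origin. Moreover, the following holds as $t\to0$.

(i) The neck radius satisfies

$$
\dot r=\frac1\pi\Big(\log\frac{6\pi}{r}-1\Big)+o(1),\qquad
r(t)=\frac t\pi\Big(\log\frac1t-\log\log\frac1t+\log(6\pi^2)+o(1)\Big).
$$

(ii) The radius of curvature of the meridian at the neck is $\big(\frac{16}{9\pi^2}+o(1)\big)r^3$. On this scale the meridian converges locally in $C^2$ to a parabola.

(iii) Near the origin the boundary is given by $z=\pm h(\rho,t)$, and $r^{-2}h(r\,\cdot\,,t)\to J_1$ locally uniformly on $[1,\infty)$.

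For Hopper's solution the radius of curvature is asymptotic to $r^3/4$, and $\dot r=\pi^{-1}\log(8/r)+o(1)$. The two problems therefore agree to leading order, as predicted in [4], and differ at the next order.

The function $J_1$ is the Johnson–Kendall–Roberts profile [12] of an adhesive elastic contact at zero load. The analogy between sintering and elastic contact appears in [13, 14]. We claim no priority for the formulas at the formal level, and we have not compared the constants with [2, 8]. Our solution is a limit of flows that start with a small smooth bridge. We do not prove that it is unique.

The difficulty lies in the three length scales $1$, $r$ and $r^3$. The meniscus relaxes much faster than the neck grows, so its stability has to be proved over many relaxation times. The gap is much thinner than it is long, so self-contact has to be excluded as well. We use the exact identity (3.3), which is Hopper's equation up to terms of lower order. Near the meniscus its principal part dissipates a Sobolev norm of third order, and this keeps the meniscus parabolic. The lower order terms are controlled by a second energy estimate, which uses that the neck moves faster than the liquid ahead of it.

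Section 2 collects notation and tools. Section 3 contains the exact identities and the class of shapes that we propagate. The velocity is estimated in Section 4, and the two energy estimates are derived in Sections 5 and 6. In Section 7 we close the estimates and prove Theorem 1.1. Two auxiliary lemmas are proved in the appendix.

## 2 Preliminaries

### 2.1 Notation

We write $\zeta=\rho+iz$, identify an axisymmetric field with $u=u_\rho+iu_z$, and put $\omega=\partial_\rho u_z-\partial_zu_\rho$. For a symmetric drop $\Omega$, we denote by $D\subset\mathbb C$ its meridian section, and by $\Omega^+$ and $\Gamma^+$ the parts of $\Omega$ and $\partial\Omega$ in $\{z>0\}$. The point $\zeta=r$ is the *tip*.

We parametrise $\partial D$ counterclockwise by the arclength $s$ from the tip. By symmetry it usually suffices to consider the arc from the tip to the upper pole. With the tangent $\tau=e^{i\vartheta}$ we have

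$$\nu=-i\tau,\qquad \kappa=\partial_s\vartheta,\qquad H=\kappa+\frac{\sin\vartheta}{\rho}.$$

The large parameter, the local length scale and the expected slope are

$$L=\log\frac1r,\qquad \ell=s+r^3,\qquad \alpha=r^{3/2}\ell^{-1/2}+\ell .$$

Inside the liquid we put $\ell=|\zeta-r|+r^3$. The two versions of $\ell$ are comparable for the drops considered below.

We write $\Lambda=(-\Delta)^{1/2}$, and $P_-$ for the projection onto negative frequencies on $\mathbb R$. Points of the upper half-plane $\mathbb H$ are denoted by $w$, with $y=\operatorname{Im}w$, $\langle w\rangle=|w|+r$ and $B_\theta^+=B_\theta\cap\mathbb H$. The notation $A=O_n(M\langle w\rangle^\gamma)$ means that $|\nabla^jA|\lesssim M\langle w\rangle^{\gamma-j}$ for $0\le j\le n$.

Definition 3.2 involves two absolute constants $K$ and $\delta$, fixed in Section 7, and an upper bound $r_1$ for the neck radius, which we decrease finitely many times. The constants $c$, $C$ and those in $\lesssim$ and $\approx$ may depend on $K$ and $\delta$, but not on $r_1$, the solution or the time. Likewise, $o(1)$ is uniform as $r\to0$.

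### 2.2 Results from the literature

Besides standard theory for scalar elliptic equations and conformal maps, we use the following facts.

*Local existence* [9, 15]. A smooth domain bounded by an embedded sphere generates a unique smooth solution of (1.1) for a short time. By uniqueness, the symmetries are preserved.

*Korn's inequality* [3]. On a John domain, $\|\nabla v\|_{L^2}\le C\|e(v)\|_{L^2}$ whenever $\operatorname{curl}v$ has mean zero. Here $C$ depends only on the John constant.

*Schauder estimates* [1, 7]. Let $k\ge2$, and consider a one-sided neighbourhood of unit size of a boundary piece that is bounded in $C^{k+3/2}$. On a smaller neighbourhood, $\|u\|_{C^{k+1/2}}+\|p\|_{C^{k-1/2}}$ is bounded by a constant times

$$\|u\|_{L^2}+\|\operatorname{div}\sigma\|_{C^{k-3/2}}+\|\operatorname{div}u\|_{C^{k-1/2}}+\|\sigma\nu\|_{C^{k-1/2}} .\tag{2.1}$$

### 2.3 Two auxiliary estimates

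Both lemmas are proved in the appendix.

**Lemma 2.1 (Weighted $\bar\partial$-problem).** Let $\gamma\in(-1,2)\setminus\mathbb Z$ and $A=O_n(\langle w\rangle^{\gamma-1})$ on $B_{2\theta}^+$. Then $A=\bar\partial A^\sharp$ on $B_\theta^+$ for some $A^\sharp=O_n(\langle w\rangle^\gamma)$.

**Lemma 2.2 (Smoothing of flat boundaries).** For every integer $k\ge3$ there are $C_k,\delta_k>0$ such that for each $\delta\le\delta_k$ there is $\lambda>0$ with the following property. Let $t_0\in[-1,0]$, and let $g$ be smooth on $B_4\times[t_0,0]$, where $B_4\subset\mathbb R^2$. Suppose that $(u,p)$ solves the Stokes equations in $\{g-4<x_3<g\}$ and satisfies both boundary conditions of (1.1) on the graph of $g$. Assume that

$$\sup_t\|g(t)\|_{C^{k+1/2}}\le\delta,\qquad |g|+|u|+|p|\le\lambda,$$

and that either $t_0=-1$ or $\|g(t_0)\|_{C^{k+1/2}}\le\delta^2$. Then $\|g(0)\|_{C^{k+1/2}(B_1)}\le C_k\delta^2$.

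## 3 Exact identities and admissible solutions

### 3.1 An axisymmetric form of Hopper's equation

The function $\Phi_1$ below is a Papkovich–Neuber potential. In the plane the terms containing $1/\rho$ are absent, and (3.3) is then equivalent to the equation of [10].

**Lemma 3.1.** For the flow in a symmetric drop, put $\Pi=-p+i\omega$ and $\Phi_1=u_z-\frac12zp$. On the boundary put $U=u-\frac12\nu$. There is a real function $\Phi_2$, vanishing on the axis, such that $\Phi=\Phi_1+i\Phi_2$ and $\Pi$ satisfy, for $\rho>0$,

$$\bar\partial\Phi=-\frac{i}{2\rho}\Phi_2,\qquad \bar\partial\Pi=-\frac i{2\rho}\omega\qquad\text{in }D,\tag{3.1}$$

$$\Phi_2=\frac12(\partial_sz+z\omega),\qquad \partial_sU=\Big(\frac\Pi2-\frac{\operatorname{Re}U}\rho\Big)\tau\qquad\text{on }\partial D.\tag{3.2}$$

Suppose that the drop moves by (1.1), and let $f(w,t)$, $w\in\mathbb R$, be a counterclockwise parametrisation of $\partial D$. Put $f'=\partial_wf$, $z=\operatorname{Im}f$, $N=f'z$ and $F=(\partial_tf-U)/f'$. Then

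$$\operatorname{Im}F=-\frac1{2|f'|},\qquad \partial_tN-\partial_w(FN)=f'\Phi-\frac{\operatorname{Re}U}{\rho}N.\tag{3.3}$$

*Proof.* For real $A$ and $B$, the equation $\bar\partial(A+iB)=-iB/(2\rho)$ means that $\partial_\rho A=\partial_zB$ and $\rho\,\partial_zA=-\partial_\rho(\rho B)$. It implies

$$\rho\,\partial_\nu A=\partial_s(\rho B).\tag{3.4}$$

For $(A,B)=(-p,\omega)$ these are the Stokes equations. Since $\Delta u_z=\partial_zp$ and $\Delta p=0$, the function $\Phi_1$ is harmonic in $\Omega$. Hence the form $\rho(\partial_\rho\Phi_1\,dz-\partial_z\Phi_1\,d\rho)$ is closed. We define $\rho\Phi_2$ as its primitive that vanishes on the axis. This gives (3.1).

On the boundary we have $\partial_\nu u_z=(e(u)\nu)_z+\frac12\omega\,\partial_sz$, as well as $\rho\,\partial_\nu p=-\partial_s(\rho\omega)$ and $\rho(\sigma\nu)_z=\rho H\cos\vartheta=\partial_s(\rho\sin\vartheta)$. Therefore

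$$\rho\,\partial_\nu\Phi_1=\tfrac12\partial_s\big(\rho\,\partial_sz+\rho z\omega\big).$$

Integrating (3.4) from a pole gives the first identity in (3.2).

The tangential stress vanishes, so

$$\partial_su=\big(e_{\tau\tau}+\tfrac i2\omega\big)\tau.\tag{3.5}$$

The normal stress condition and $e_{\nu\nu}=-e_{\tau\tau}-u_\rho/\rho$ give $\kappa=p+2e_{\tau\tau}+2\operatorname{Re}U/\rho$. Together with $\partial_s\nu=\kappa\tau$, this proves the second identity in (3.2).

Finally, $\partial_tf-u$ is tangential. This gives the value of $\operatorname{Im}F$ and shows that $\partial_tz-F\partial_wz=u_z+\frac i2\partial_sz$. Hence

$$\partial_tN-\partial_w(FN)=f'\big(u_z+\tfrac i2\partial_sz\big)+z\,\partial_wU,$$

and (3.3) follows from (3.2). ∎

### 3.2 Admissible drops

Let $\Theta(s)$ be the tangent angle of the parabola $z^2=2\rho$ at arclength $s$ from its vertex. A surface is *$(k,\delta)$-flat at a point on the scale $d$* if, after magnification by $1/d$, it contains a graph through that point, over the unit disc of the tangent plane, with $C^{k+1/2}$-norm at most $\delta$.

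**Definition 3.2.** A symmetric drop with $r\le r_1$ is *admissible* if it satisfies the following conditions.

- **(A1)** For some $R\in[r^3/10,r^3]$ we have $|\vartheta-\Theta(s/R)|\le r^{1/4}$ for $0\le s\le r^2$.
- **(A2)** We have $K^{-1}\alpha\le\vartheta\le K\alpha$ for $0\le s\le1$.
- **(A3)** We have $|\vartheta-s|\le r^{9/10}/\ell$ between the tip and the upper pole.
- **(A4)** The boundary is $(1001,\delta)$-flat at every point on the scale $\ell\,(r_1\ell)^{10^{-6}}$.

No exponent here is meant to be optimal. The high order in (A4) only serves to make the loss in the next lemma small.

**Lemma 3.3.** On an admissible drop we have, for $j\le30$,

$$
\begin{aligned}
\ell^j|\partial_s^j(\vartheta-\Theta(s/R))|&\le r^{1/5}&&(s\le r^2),\\
\ell^j|\partial_s^j\vartheta|&\le r^{-1/20}\alpha&&(s\le1),\\
\ell^j|\partial_s^j(\vartheta-s)|&\le r^{4/5}/\ell .
\end{aligned}\tag{3.6}
$$

*Proof.* By (A4), $\ell^{1000}|\partial_s^{1000}\vartheta|\lesssim r^{-1/250}$. On an interval of length $\approx\ell$, each of the three functions is bounded by the number $\eta\gtrsim r$ supplied by (A1), (A2) or (A3). By interpolation, its scaled derivatives of order at most $30$ are bounded by $C\eta\,(r^{-1-1/250})^{3/100}$. The factor multiplying $\eta$ is $o(r^{-1/20})$. ∎

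We record some consequences. Using the three estimates for $s\le r^2$, for $r^2\le s\le r^{1/2}$ and for $s\ge r^{1/2}$ respectively, we get $|\partial_s^j\vartheta|\lesssim\ell^{-j}$ for $j\le30$. So the liquid side of the boundary is uniformly regular on the scale $\ell$. All local elliptic estimates below are applied on this scale and on this side only, so that the width of the gap plays no role in them.

For $0<s\le1$ we have $0<\vartheta<\pi/2$, and the boundary is a graph $z=h(\rho)$. Integration of $e^{i\vartheta}$ gives

$$0\le z\lesssim\ell\alpha,\qquad\text{and}\qquad |H-2|\lesssim r^{4/5}\ell^{-2}\quad\text{for }s\ge r^{1/2}.\tag{3.7}$$

Near the pole the second bound uses that $\sin\vartheta/\rho$ is an average of $\kappa$.

Finally, $\Omega^+$ is a John domain with a uniform constant. A point with $|\zeta-r|\le r/2$ is first moved a distance $r/4$ in the direction $-1+i$ and then along a segment to $e_z$. All other points are joined to $e_z$ directly.

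### 3.3 Approximating solutions

Let $h_\circ=1-\sqrt{1-\rho^2}$. Fix a cutoff $\chi$ that equals one on $[0,1/4]$ and vanishes near $1/2$. For $r_0<r_1$ we replace the two facing caps $\{\rho\le1/2\}$ of $\partial\Omega_\circ$ by $z=\pm h$, where

$$h=h_\circ+\chi\,h_\circ\Big(\frac{2J_{r_0}}{\rho^2}-1\Big),\qquad r_0\le\rho\le\tfrac12.\tag{3.8}$$

We have $J_a=a^2J_1(\cdot/a)$ and $J_1'\approx(\rho-1)^{-1/2}+\rho-1$. The quotient $J_1/\sqrt{\rho-1}$ is analytic at $\rho=1$, with value $4\sqrt2/(3\pi)$. At infinity, $J_1=\frac12\rho^2-\frac13+O(\rho^{-3})$, and this expansion can be differentiated.

Hence (3.8) defines a symmetric drop with $|\partial_s^j\vartheta|\le C_j\alpha\ell^{-j}$ for all $j$, and

$$|h'-h_\circ'|\lesssim r_0^3\rho^{-2}+r_0^2\qquad(\rho\ge2r_0).\tag{3.9}$$

This drop satisfies (A1) with $R=16r_0^3/(9\pi^2)$ and error $O(r_0)$, (A2) with an absolute constant, (A3) with error $O(r_0/\ell)$, and (A4) with a norm that tends to zero with $r_1$.

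An *admissible solution* is a smooth solution of (1.1) on a compact time interval that starts from (3.8) and consists of admissible drops.

## 4 Velocity estimates

We compare the flow with the ring flow of [4], corrected near the tip by Hopper's flow past a parabola [11].

**Proposition 4.1.** The flow in an admissible drop satisfies

$$|u|\le\frac1{2\pi}\log^+\frac r\ell+C,\qquad|u_z|\lesssim1,\qquad|\nabla^ju|+|\nabla^{j-1}p|\lesssim\ell^{-j}\quad(1\le j\le25).\tag{4.1}$$

At the tip,

$$u_\rho=\frac1{2\pi}\Big(\log\frac{64r}R-2\Big)+O(r^{1/100}).\tag{4.2}$$

*Proof.* Let $a=r+R/2$ be the focus of the parabola in (A1), and put $Z=\zeta-a$. Then $|Z|\approx\ell$ in the liquid.

**Step 1: The ring flow.** Put

$$A=\frac a{4\pi}\int_0^{2\pi}\frac{\cos\varphi\,d\varphi}{\sqrt{\rho^2+a^2+z^2-2a\rho\cos\varphi}},\qquad p^0=-\frac2\rho\partial_\rho(\rho A),\qquad u^0=\partial_z(zA)+\frac i2zp^0.$$

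Since $(\Delta-\rho^{-2})A=0$ off the ring $Z=0$, this is a Stokes flow there, and its stress satisfies $\sigma^0e_z=0$ on $\{z=0\}$. It obeys

$$|\sigma^0|+\ell|\nabla\sigma^0|\lesssim\ell^{-1}(1+\ell/r)^{-2},\qquad|\sigma^0e_z|\lesssim|z|\,\ell^{-2}(1+\ell/r)^{-2}.\tag{4.3}$$

For $|Z|\le a/2$, the classical expansion of the elliptic integral gives

$$A=\frac1{2\pi}\Big(\log\frac{8a}{|Z|}-2\Big)+A_1,\qquad|\nabla^jA_1|\lesssim a^{-1}|Z|^{1-j}\log\frac a{|Z|}.\tag{4.4}$$

**Step 2: The flow past a parabola.** Any holomorphic functions $\phi$ and $\mathcal S$ define a planar Stokes flow by

$$u=\phi-\zeta\overline{\phi'}+\overline{(\mathcal S\phi)'},\qquad-p+i\omega=4\phi'.$$

Put $X=\sqrt{-2Z/R}$, with $\operatorname{Re}X>0$. The parabola $z^2=2R(\rho-r)$ is the line $X=1-ib$, $b\in\mathbb R$. Let $u^P$ be the flow given by

$$\phi=-\frac{\mu}{2\pi}\coth\frac\mu2,\qquad\cosh\mu=X-1,\qquad\mathcal S=a-\frac R2(2-X)^2.$$

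Being even in $\mu$, the function $\phi$ is holomorphic for $X\notin(-\infty,0]$. On the parabola we have $\mu=\operatorname{arsinh}b-i\pi/2$, $\coth(\mu/2)=\tau$, $\mathcal S=\bar\zeta$ and $\mathcal S'=\bar\tau^2$. Thus

$$u^P=\phi+\tau^2\bar\phi=-\frac{\operatorname{arsinh}b}{\pi}\,\tau=2\phi+\frac\nu2 .$$

In particular $u^P$ vanishes at the tip. For any such flow, $\partial_s(u-2\phi)=(e_{\tau\tau}+p/2)\tau+e_{\nu\tau}\nu$. Hence $\sigma^P\nu=-\kappa\nu$ on the parabola.

Let $u^S$ be the flow given by $\phi^0=-\frac1{2\pi}\log(2X)$ and $\mathcal S=\zeta$. Explicitly,

$$u^S=-\frac1{2\pi}\log\frac{8|Z|}R+\frac1{4\pi}\Big(\frac Z{\bar Z}-1\Big).$$

By (4.4), in the liquid and for $|Z|\le a/2$,

$$u^0=\frac1{2\pi}\Big(\log\frac{64a}R-2\Big)+u^S+O(L\ell/r),\tag{4.5}$$

and the meridian components of $\sigma^0-\sigma^S$ are $O(L/r)$.

In this region $|X|\approx1/\alpha$, $\mathcal S-\zeta=2R(X-1)$ and $|\phi-\phi^0|\lesssim|X|^{-1}\log(2+|X|)$. By Cauchy's estimates, $u^1=u^P-u^S$ and its pressure $p^1$ satisfy

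$$\ell^j|\nabla^ju^1|+\ell^{j+1}|\nabla^jp^1|\lesssim\min(1,L\alpha).\tag{4.6}$$

**Step 3: The residual.** Write $u^1=(\partial_z-i\partial_\rho)\psi$ with $\psi$ odd in $z$. Let $\chi$ be a cutoff on the scale $a$, radial in $Z$, equal to one for $|Z|\le a/4$ and supported in $|Z|\le a/2$. Put

$$u^*=u^0+\frac a\rho(\partial_z-i\partial_\rho)(\chi\psi),\qquad p^*=2+p^0+\chi p^1 .$$

Then $\operatorname{div}u^*=0$. Since $u^1$ solves the planar equations, $\operatorname{div}\sigma^*$ is supported in $\{\ell\le r\}$ and bounded by $CL\alpha/(r\ell)$. We claim that $g=-H\nu-\sigma^*\nu$ satisfies

$$|g|\lesssim r^{1/5}\ell^{-1}\quad(s\le r),\qquad|g|\lesssim r^{11/20}\ell^{-3/2}\quad(s\ge r),\qquad\Big|\int_{\Gamma^+\cap\{s\ge r\}}g_z\Big|\lesssim r^2L.\tag{4.7}$$

For $s\le r^2$ we compare with the point of the parabola that has the same arclength. By (3.6), the positions, normals and curvatures differ by $O(r^{1/5}\ell)$, $O(r^{1/5})$ and $O(r^{1/5}/\ell)$. Moreover $\sigma^*\nu=\sigma^P\nu+O(L/r)$ and $H=\kappa+O(1/r)$. This gives the claim in this range.

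For $r^2\le s\le r^{1/2}$, each term of $g$ is $O(r^{-1/20}\alpha/\ell)$, by (3.6), (3.7), (4.3) and (4.6). For $s\ge r^{1/2}$ we have $|g|\lesssim r^{4/5}\ell^{-2}+r^2\ell^{-3}$. The pointwise bounds follow.

For the integral, $-\rho H\nu_z=\partial_s(\rho\sin\vartheta)$ and $2\rho\nu_z=-\partial_s\rho^2$ each contribute $O(r^2)$. The remaining term is bounded by $|\sigma^0e_z|\lesssim r^2\ell^{-2}$ and contributes $O(r^2L)$.

**Step 4: The energy estimate.** Let $v=u-u^*$ and $\epsilon=r^{-1/2}\|\nabla v\|_{L^2(\Omega^+)}$. Cover $\Omega^+$ by $O(L)$ overlapping shells $\{\ell\approx\lambda\}$, with $\lambda$ dyadic. We use the Poincaré and trace inequalities in the meridian plane for $\lambda\ll r$, and in space otherwise. They show that $v_\rho$ and $v_z$ deviate from their averages over a shell by $O(\epsilon(1+\lambda/r)^{-1/2})$ in quadratic mean, both on the shell and on its part of $\partial\Omega^+$.

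Now $|v_\rho|/\rho\le|\nabla v|$, and $v_z=0$ on $\{z=0\}$. Summing over neighbouring shells, we find that $|v|\lesssim L\epsilon$ in quadratic mean on every shell and its boundary part. In the same sense, $|v-v_\infty e_z|\lesssim\epsilon(r/\lambda)^{1/2}$ for $\lambda\ge r$, with a constant $|v_\infty|\lesssim\epsilon$.

By axisymmetry, $\operatorname{curl}v$ has mean zero on $\Omega^+$. Korn's inequality and (4.7) give

$$r\epsilon^2\lesssim2\int_\Omega|e(v)|^2=\int_{\partial\Omega}g\cdot v+\int_\Omega\operatorname{div}\sigma^*\cdot v\lesssim\big(L^2r^{6/5}+Lr^{21/20}+L^2r^2\big)\epsilon .$$

Hence $\epsilon\lesssim Lr^{1/20}$.

We apply (2.1) on the scale $\ell$ to $u$ minus a constant. Together with interior estimates, this gives the derivative bounds in (4.1). Interpolating between $|\nabla v|\lesssim1/\ell$ and the mean bound yields $|v|\lesssim(L\epsilon)^{1/4}\lesssim r^{1/100}$. The remaining assertions now follow from (4.4)–(4.6) and the vanishing of $u^P$ at the tip. ∎

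From now on we consider an admissible solution. By (4.2),

$$\dot r=\frac L\pi+O(1),\qquad t\le r,\qquad t\lesssim\frac rL,\qquad\int_0^tL\,dt'\lesssim r.\tag{4.8}$$

## 5 $H^8$-estimates for the gap

The aim of this section is to remove the loss $r^{-1/20}$ in (3.6) on the scale of the neck. We first bound $\Phi_2$.

**Lemma 5.1.** In $D\cap\{\rho>0\}$ we have $|\Phi_2|\lesssim\rho+Lr^2(\rho\ell)^{-1/2}$. In particular, $|\Phi_2|\lesssim L\alpha$ where $\rho\approx r+\ell$.

*Proof.* By (3.1), $\psi=\rho^{1/2}\Phi_2$ solves $(\partial_\rho^2+\partial_z^2)\psi=\frac34\rho^{-2}\psi$ and vanishes on the axis. The function $\rho^{3/2}$ solves the same equation, and positive harmonic functions of $\zeta$ are supersolutions. By (3.2), (3.7) and (4.1), we have $|\psi|\lesssim\rho^{3/2}+r^2\ell^{-1/2}$ on $\partial D$. Near the poles this uses that $\partial_sz$ and $\omega$ are $O(\rho)$.

Regard $\sqrt{\zeta-r}$ as a point of $\mathbb H$, and let $\psi_1$ be the Poisson integral of $(|\cdot|+r^{3/2})^{-1}$ at this point. Then $\ell^{-1/2}\lesssim\psi_1\lesssim L\ell^{-1/2}$. The maximum principle gives $|\psi|\lesssim\rho^{3/2}+r^2\psi_1$. ∎

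**Proposition 5.2.** For $s\le1/5$ and $j\le7$ we have

$$|\partial_s^jz|\lesssim\ell^{1-j}\alpha\,(1+r/\ell)^{1/20}.$$

*Proof.* For $x\in[r^3,1/4]$ put $\beta(x,t)=(r^{3/2}x^{-1/2}+x)(1+r/x)^{1/20}$. Let

$$M=\sup_{t,x}\ \frac{x^{13/2}}{\beta(x,t)}\,\|\partial_\rho^8h\|_{L^2(|\rho-r-x|<x/4)} ,$$

which is finite. By (3.6), (3.7) and the Sobolev inequality, it suffices to show that $M\lesssim1$. The quantity under the supremum is bounded at $t=0$. By (3.6), it is also bounded if $x\le r^2$ or $x\ge r^{1/3}$.

**Step 1: The equation for $h$.** Let $r^2\le x\le r^{1/3}$, so that $\alpha\lesssim r^{1/3}$ on this scale. We move $r+x$ to the origin and divide lengths and time by $x$. On $(-\frac34,\frac34)$ we then have

$$\|h\|_{H^8}\lesssim(1+M)\beta,\qquad\|h\|_{C^{12}}\lesssim r^{-1/20}\alpha,$$

while $p$ and $\nabla u$ are bounded in $C^{12}$. Denote by $\mathcal R$ any function of $\rho$ whose $H^8$-norm is $O((M+L)\beta)$. By (3.2), $\Phi_2=\frac12h'+\mathcal R$ on the graph.

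We apply local estimates for the Dirichlet problem to $\Phi_2$, using Lemma 5.1, and recover $\nabla\Phi_1$ from (3.1). On a slightly smaller region above the graph this gives, for some real constant $c_0$,

$$\|\Phi-c_0\|_{H^{15/2}}\lesssim(M+L)\beta,\qquad\|\Phi-c_0\|_{C^{10}}\lesssim r^{-1/20}\alpha .$$

We flatten the graph by $z\mapsto z-h$. This adds the term $\frac12h'\partial_z\Phi$ to (3.1), and its $C^8$-norm is $O(r^{-1/10}\alpha^2)=O(\beta)$.

Let $\chi_1$ be a cutoff equal to one near $[-\frac12,\frac12]$, and put $\tilde\Phi=\chi_1(\Phi-c_0)$. Then $\|\bar\partial\tilde\Phi\|_{H^{15/2}}\lesssim(M+L)\beta$. At a frequency $k<0$, the Fourier transform of the trace of $\tilde\Phi$ is

$$2i\int_0^\infty e^{-|k|z}\,\widehat{\bar\partial\tilde\Phi}(k,z)\,dz .$$

Hence $P_-\tilde\Phi=\mathcal R$. Taking real parts gives $\operatorname{Re}\tilde\Phi=-\mathcal H\operatorname{Im}\tilde\Phi+\mathcal R$, where $\mathcal H$ is the Hilbert transform, with $\mathcal H\partial_\rho=\Lambda$. Since $u_z=\Phi_1+\frac12hp$, we obtain

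$$\partial_th+u_\rho h'+\tfrac12\Lambda(\chi_1h)=c_0+\mathcal R\qquad\text{on }(-\tfrac12,\tfrac12).\tag{5.1}$$

**Step 2: Following a particle.** We return to the original variables. Fix a time $t_1$ and a boundary particle with radial position $r(t)+x(t)$, such that $r^2\le x\le r^{1/3}$ at time $t_1$. As long as $x\ge r^2$, (4.1) and (4.8) give

$$-\dot x=\dot r-u_\rho\ge L/7.$$

So $x\ge r^2$ at all earlier times. Let $t_0$ be the last time up to $t_1$ at which $x=r^{1/3}$, or $t_0=0$ if there is none.

Choose an even cutoff $\chi$ that is nonincreasing on $\mathbb R_+$, equals one on $[-\frac14,\frac14]$ and is supported in $(-\frac12,\frac12)$. Put

$$\eta=\chi\Big(\frac{\rho-r-x}{x}\Big),\qquad Y=\|\eta\,\partial_\rho^8h\|_{L^2}.$$

Since $\dot x<0$, and since $u_\rho$ oscillates by $O(1)$ on the support of $\eta$, we have $\partial_t\eta+u_\rho\partial_\rho\eta\le C/x$. We differentiate (5.1) eight times and test with $\eta^2\partial_\rho^8h$. The transport term is integrated by parts. The operator $\Lambda$ is nonnegative, and $[\Lambda,\eta]$ has norm $O(1/x)$ on $L^2$. This yields

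$$\frac d{dt}Y^2\le C(M+L)\,x^{-15/2}\beta\,Y .$$

We integrate using $dt\le7|dx|/L$. Since $\beta$ increases with $t$ and $\beta/x$ decreases with $x$, we find

$$Y(t_1)\lesssim\Big(1+\frac M{\log(1/r_1)}\Big)\,x(t_1)^{-13/2}\beta(x(t_1),t_1).$$

Taking the supremum and absorbing the term with $M$ gives $M\lesssim1$. ∎

**Corollary 5.3.** For $2r\le\rho\le1/8$ we have $|h'-h_\circ'|\lesssim r^3\rho^{-2}+r/L$.

*Proof.* In this range, Lemma 5.1, Proposition 5.2 and Schauder estimates give $|\nabla\Phi|\lesssim1+Lr^2\rho^{-2}$ on the boundary. Hence

$$|\partial_th'|=\big|\partial_\rho\big(\Phi_1+\tfrac12hp-u_\rho h'\big)\big|\lesssim1+Lr^2\rho^{-2}.$$

We integrate in time at fixed $\rho$ and use (3.9) and (4.8). ∎

## 6 $H^3$-estimates at the tip

Let $f(\cdot,t)$ be the conformal map of $\mathbb H$ onto $D$ with $f(0)=r$ and $f(i)=0$. By symmetry, $f(-\bar w)=\overline{f(w)}$, and $B_1^+$ corresponds to $\{\rho>0\}$. As $r\to0$, the domains $D/r$ converge to the plane slit along the real half-lines $|\rho|\ge1$. By Carathéodory's theorem,

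$$f/r\to f_*(w)=\frac{1+w^2}{1-w^2}\quad\text{locally uniformly in }\mathbb H.\tag{6.1}$$

**Lemma 6.1.** On a half-disc $B_{\theta_0}^+$ of fixed radius,

$$|f'|\approx r\langle w\rangle,\qquad f'=O_{20}(r\langle w\rangle),\qquad\ell\circ f\approx r\langle w\rangle^2 .$$

Moreover, $|\partial_tf/f'|\lesssim L/r$ on each fixed half-circle $|w|=\theta<\theta_0$.

*Proof.* Consider $y=\operatorname{Im}f^{-1}$ as a harmonic function of $\xi=\sqrt{\zeta/r-1}\in\mathbb H$. For $|\xi|<1$ we have $0\le y\le1$, and by (3.7) the boundary lies in $\{0<\operatorname{Im}\xi\le Cr\}$. By (6.1), $y\approx1$ at $\xi=i/2$. Comparison with half-discs gives

$$c(\operatorname{Im}\xi-Cr)\le y\le C\operatorname{Im}\xi\qquad(|\xi|\le3/4).$$

By Harnack's inequality, $y\approx(\ell/r)^{1/2}$ at points whose distance from the boundary is comparable to $\ell$. Hopf's lemma, Koebe's theorem and Schauder estimates on the scale $\ell$ then give

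$$|\nabla_\zeta y|\approx(r\ell)^{-1/2},\qquad|\nabla_\zeta^jy|\lesssim r^{-1/2}\ell^{1/2-j}\qquad(|\xi|\le1/2,\ j\le25).$$

Integration and the chain rule give the first three assertions.

Let $\tilde f$ be the corresponding map on the unit disc, with $\tilde f(0)=0$ and $\tilde f'(0)>0$, and put $k=1/|\tilde f'|$ on the boundary. The function $\partial_t\tilde f(\varpi)/(\varpi\tilde f'(\varpi))$ is the Schwarz integral of $k\,u\cdot\nu$. We have $k\approx(r\ell)^{-1/2}$ for $\ell\le cr$. Elsewhere $k\lesssim1/r$, because $k$ is the normal derivative of the Green function with pole at $0$, which is bounded outside $B_{r/2}$. Since $|u\cdot\nu|\lesssim1+L\alpha$ near the tip and $|u|\lesssim1$ elsewhere, the $L^1$-norm of the data is

$$\int_{\partial D}|u\cdot\nu|k^2\,ds\lesssim\int_0^r\frac{1+L\alpha}{r\ell}\,ds+\frac1r\lesssim\frac Lr .$$

Near $w=\pm\theta$ the data are $O(1/r)$ in $C^1$. The last assertion follows. ∎

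We now regard all functions as functions of $w$. The next result is the main estimate of the paper.

**Proposition 6.2.** There is a constant $\theta>0$ such that $\|z\|_{C^{3/2}([-\theta/2,\theta/2])}\lesssim r^2$.

*Proof.* By Lemma 6.1, Propositions 4.1 and 5.2, Lemma 5.1 and Schauder estimates for $\Phi_2$, we have near $w=0$

$$
\begin{aligned}
\omega&=O_{10}(r^{-1}\langle w\rangle^{-2}),&\operatorname{Re}U/\rho&=O_{10}(r^{-1}\langle w\rangle^{-1/10}),\\
N&=O_7(r^3\langle w\rangle^{19/10}),&\Phi_2&=O_5(rL\langle w\rangle^{-11/10}).
\end{aligned}\tag{6.2}
$$

We take $\theta$ so small that these bounds and the decompositions below hold on $B_{8\theta}^+$.

**Step 1: The drift.** By (3.1), $\bar\partial_w\Pi=-i\overline{f'}\omega/(2\rho)=O_{10}(r^{-1}\langle w\rangle^{-1})$. By Lemma 2.1 there is a holomorphic $\Pi_1$ with

$$\Pi-\Pi_1=O_{10}(r^{-1}\langle w\rangle^{-1/10}).$$

By averaging we may assume that $\Pi_1(-\bar w)=\overline{\Pi_1(w)}$. Define the holomorphic functions

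$$U_1=U(0)+\frac12\int_0^w\Pi_1f'\,dw,\qquad F_1=\frac{\partial_tf-U_1}{f'}.$$

Then $|U_1|\lesssim L$. By (3.2), $U-U_1=O_{10}(\langle w\rangle^{19/10})$ on the real axis. For small $\theta$, (3.3) therefore gives $-\operatorname{Im}F_1\approx1/(r\langle w\rangle)$ there.

Let $\chi_0\ge0$ be an even cutoff, equal to one on $[-4\theta,4\theta]$ and supported in $(-5\theta,5\theta)$. Let $F_0$ be the holomorphic function on $\mathbb H$ that decays at infinity and satisfies $\operatorname{Im}F_0=\chi_0\operatorname{Im}F_1$ on $\mathbb R$. The difference $F_1-F_0$ extends to $B_{4\theta}$ by reflection, and it vanishes at $0$ by symmetry. On $|w|=3\theta$ it is $O(L/r)$, by Lemma 6.1 and because $\|\operatorname{Im}F_0\|_{L^1(\mathbb R)}\lesssim L/r$. Consequently

$$F-F_0=O_5(r^{-1}L\langle w\rangle^{9/10})\qquad\text{on }(-2\theta,2\theta).\tag{6.3}$$

The function $\mathsf d=-\operatorname{Im}F_0$ is a positive Poisson integral, so $|y\,\partial_y\mathsf d|\le\mathsf d$. Restricting the integral to an interval of length $\approx\langle w\rangle$ about the origin gives

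$$\mathsf d(w)\gtrsim\frac y{r\langle w\rangle^2}\log\Big(1+\frac{\langle w\rangle}r\Big)\gtrsim\frac Lr\,y\,\langle w\rangle^{-3/2}\qquad\text{in }B_1^+.\tag{6.4}$$

For the last inequality, distinguish the cases $\langle w\rangle\le L^{-2}$ and $\langle w\rangle\ge L^{-2}$.

**Step 2: The source.** By (3.1) and (6.2),

$$\bar\partial_w(f'\Phi)=-\frac{i|f'|^2}{2\rho}\Phi_2=O_5(r^2L\langle w\rangle^{9/10}).$$

Lemma 2.1 gives a holomorphic $\mathcal A$ with $f'\Phi-\mathcal A=O_5(r^2L\langle w\rangle^{19/10})$. Since $\Phi_1=0$ on the imaginary axis, integration of (3.1) shows that $|\mathcal A|\lesssim r^2L$ for $\theta/2\le|w|\le4\theta$.

Let $\chi$ be an even cutoff, equal to one on $[-\theta,\theta]$ and supported in $(-2\theta,2\theta)$. Then (3.3) becomes

$$\partial_t(\chi N)-\partial_w(F_0\chi N)=\chi\mathcal A+S,\tag{6.5}$$

where, by (6.2) and (6.3),

$$S=\chi\Big[\partial_w\big((F-F_0)N\big)-\frac{\operatorname{Re}U}\rho N+f'\Phi-\mathcal A\Big]-\chi'F_0N=O_4(r^2L\langle w\rangle^{9/5}).$$

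Let $\eta$ be a cutoff equal to one on $[0,\frac12]$ and supported in $[0,1]$. We extend the right side of (6.5) to $w=x+iy$ by

$$\Sigma=\sum_{j=0}^3\frac{(iy)^j}{j!}\Big[\eta(y/\theta)\,\chi^{(j)}(x)\,\mathcal A(w)+\eta(y/\langle x\rangle)\,S^{(j)}(x)\Big].$$

This function is supported in $|w|\le1$, and

$$|\bar\partial\Sigma|\lesssim r^2L\,y^3\langle w\rangle^{-11/5}.\tag{6.6}$$

**Step 3: The energy estimate.** Let $Q=P_-(\chi N)$. The function $\bar Q$ extends holomorphically to $\mathbb H$. Let $G$ be its sixth derivative, which is smooth up to the boundary and decays like $|w|^{-7}$. Since $\int_0^\infty e^{-2ky}y^5\,dy=\frac{15}8k^{-6}$, Plancherel's theorem gives

$$\int_{\mathbb H}\bar G\,g\,y^5=-\frac{15}8\int_{\mathbb R}\chi N\,g\tag{6.7}$$

for every $g$ in the Hardy space. The same identity holds with $\partial_tG$ and $\partial_t(\chi N)$ in place of $G$ and $\chi N$. Put

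$$E=\int_{\mathbb H}|G|^2y^5=\frac{15}8\|Q'''\|_{L^2(\mathbb R)}^2 .$$

We test (6.5) with $G$, and apply (6.7) with $g=F_0G'$. This gives

$$\dot E=-2\operatorname{Re}\int_{\mathbb H}F_0G'\bar G\,y^5-\frac{15}4\operatorname{Re}\int_{\mathbb R}\Sigma G .$$

Regard $F_0$ as a vector field. Then $2\operatorname{Re}(F_0G'\bar G)=F_0\cdot\nabla|G|^2$ and $\operatorname{div}F_0=-2\partial_y\mathsf d$. The first term therefore equals

$$-\int_{\mathbb H}|G|^2\big(5\mathsf d+2y\,\partial_y\mathsf d\big)y^4\le-3\int_{\mathbb H}|G|^2\mathsf d\,y^4 .$$

In the second term, $\int_{\mathbb R}\Sigma G=2i\int_{\mathbb H}G\,\bar\partial\Sigma$. Put $I=\int_{B_1^+}|G|^2y^5\langle w\rangle^{-3/2}$. By (6.4), (6.6) and the Cauchy–Schwarz inequality,

$$\dot E\le-c\,\frac Lr\,I+Cr^2L\,I^{1/2}\Big(\int_{B_1^+}y\,\langle w\rangle^{-29/10}\Big)^{1/2}.$$

The last integral is bounded uniformly in $r$. Hence $\dot E\le Cr^5L\le Cr^5\dot r$, and so $E\le E(0)+Cr^6$.

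**Step 4: The initial energy.** At $t=0$ the meridian near the tip is parametrised by

$$\zeta_0(b)=r\big(1+b^2+ir\,g_0(b)\big),\qquad b\in\mathbb R .$$

By (3.8), $g_0$ is odd, holomorphic and uniformly bounded on a fixed disc, where $\operatorname{Re}g_0'\ge c$. The difference quotients of $\zeta_0$ on the closed upper half-disc have positive imaginary part. So $\zeta_0$ is injective there and maps a smaller half-disc into $D$.

The map $f^{-1}\circ\zeta_0$ is bounded by one and real on the real axis. By Lemma 6.1, its derivative at $0$ is comparable to one. By reflection, it has a bounded holomorphic inverse on a fixed disc. Hence $f/r$ and $z/r^2$ are uniformly analytic near $0$. If $\theta$ was chosen small enough, then $E(0)\lesssim r_0^6$.

**Step 5: Recovering the height.** We now have $\|Q\|_{H^3}\lesssim r^3$, and thus $\|Q\|_{C^{5/2}}\lesssim r^3$. Let $Q_1$ be $Q$ minus its quadratic Taylor polynomial at $0$. By Lemma 6.1,

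$$|\partial_w^j(Q_1/f')|\lesssim r^2|w|^{3/2-j}\qquad(j\le2).$$

So $Q_1/f'$ is $O(r^2)$ in $C^{3/2}([-\theta,\theta])$.

The function $\chi N-Q_1$ extends holomorphically to $\mathbb H$ and is $O(r^3)$ on $B_\theta^+$. Since $f'$ has no zeros, $z-Q_1/f'$ is the trace on $(-\theta,\theta)$ of a holomorphic function on $B_\theta^+$. This function is $O(r^2)$ on $\partial B_\theta^+$, and hence inside. Because $z$ is real, its imaginary part on the real axis is $-\operatorname{Im}(Q_1/f')$. Schauder estimates for the Dirichlet problem bound it by $Cr^2$ in $C^{3/2}(B_{\theta/2}^+)$. The claim follows. ∎

## 7 Uniform regularity and the neck law

### 7.1 The profile of the gap

So far all constants depend on $K$. We remove this dependence by identifying the limiting shape.

**Proposition 7.1.** As $r\to0$, uniformly among admissible solutions, $r^{-2}h(r\,\cdot\,)\to J_1$ locally uniformly on $[1,\infty)$ and in $C^1_{\mathrm{loc}}(1,\infty)$.

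*Proof.* Take a sequence of admissible solutions and times $t$ with $r=r(t)\to0$, and extend $h$ by zero to $\rho<r$. By (3.7) and Proposition 5.2, a subsequence of the rescaled profiles converges in the stated sense to a continuous function $\mathsf h$. We may also assume that $r_0/r\to a\in[0,1]$. By Corollary 5.3, $|\mathsf h'-\rho|\lesssim\rho^{-2}$ for $\rho\ge2$. So $g=\mathsf h-J_1$ is a bounded radial function on $\mathbb R^2$ that vanishes on the unit disc.

**Step 1: Harmonic moments.** Let $\varphi$ be smooth and radial on $\mathbb R^2$. Assume that it vanishes near the closed unit disc and equals a constant $\varphi_\infty$ near infinity. Suppose first that $\int(\varphi-\varphi_\infty)=0$. The Poisson extension $W$ of $\varphi(\cdot/r)$ to $\{z>0\}$ then satisfies

$$|W-\varphi_\infty|\lesssim(1+|\zeta|/r)^{-4},\qquad|\nabla W|\lesssim r^{-1}(1+|\zeta|/r)^{-5},$$

with constants depending on $\varphi$.

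At every time $t'\le t$, both $W$ and $\Phi_1$ vanish on $\Omega\cap\{z=0\}$. By Green's formula and (3.4),

$$\int_{\Gamma^+}\Phi_1\,\partial_\nu W=-\int_{\Gamma^+}\Phi_2\,\partial_sW .$$

On $\Gamma^+$ we have $|\Phi_2|+|zp|+|\nu_\rho|\lesssim\alpha$. Therefore

$$\Big|\frac d{dt'}\int_{\Omega^+}\partial_zW\Big|=\Big|\int_{\Gamma^+}\partial_zW\,u\cdot\nu\Big|\lesssim\int_{\Gamma^+}\alpha(1+|u|)|\nabla W|\lesssim r^2,$$

where the last step uses (4.1) and $r(t')\le r$. Since $t\lesssim r/L$, the quantity $\int_{\Omega^+}\partial_zW=\int_{\Gamma^+}W\nu_z$ changes by $o(r^3)$ between the times $0$ and $t$.

The part of $\Gamma^+$ outside the graph over $\{\rho\le1/8\}$ contributes $O(r^4)$ to this change. The graph contributes

$$-\int_{\rho\le1/8}\big[W(\rho,h(\rho,t))-W(\rho,h(\rho,0))\big].$$

We divide by $r^3$ and use dominated convergence, with $h\lesssim r^2+\rho^2$. This gives

$$\int_{\mathbb R^2}(\mathsf h-J_a)\,\Lambda\varphi=0.\tag{7.1}$$

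The condition on the mean can now be dropped. Indeed, it can be restored by subtracting $n^{-2}\varphi_1(\cdot/n)$, where $\varphi_1$ is supported in $\{1<\rho<2\}$. This changes $\Lambda\varphi$ by $O(1/n)$ in $L^1$, and $\mathsf h-J_a$ is bounded.

**Step 2: Identification.** Let $b_a=\arccos(a/\rho)$ for $\rho\ge a$, and $b_a=0$ otherwise. The function $1-\frac2\pi b_a$ is the trace of the equilibrium potential of the disc of radius $a$. Its image under $\Lambda$ is a measure of mass $4a$ on that disc. Hence $\int b_a\Lambda\varphi=2\pi a\varphi_\infty$ for $a\le1$.

Differentiating (1.2) in $a$ shows that

$$J_a=\frac{\rho^2}2-\frac4\pi\int_0^aa'b_{a'}\,da'+\frac{4a^2}{3\pi}b_a .$$

Thus $\int(J_a-\rho^2/2)\Lambda\varphi=0$ for all $a\le1$, and (7.1) becomes $\int g\,\Lambda\varphi=0$.

Taking $\varphi_\infty=0$, we see that the evenly reflected Poisson extension of $g$ is harmonic in $\mathbb R^3$ off the unit disc. It is bounded and continuous, and it vanishes on the disc. It has a limit at infinity, so the maximum principle shows that $g$ is a multiple of $b_1$. Taking $\varphi_\infty=1$ gives $g=0$. ∎

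### 7.2 Closing the estimates

**Proposition 7.2.** The constants $K$, $\delta$ and $r_1$ can be chosen so that every admissible solution satisfies (A1)–(A4) with $r^{1/4}$, $K$, $r^{9/10}$ and $\delta$ replaced by half their values. In (A1) one can take

$$R=\Big(\frac{16}{9\pi^2}+o(1)\Big)r^3.\tag{7.2}$$

*Proof.* **Step 1: Condition (A1).** By Proposition 6.2, the odd function $m=z/r^2$ is bounded in $C^{3/2}$. Taking the Schwarz integral of a cutoff of $m$, we write

$$f/r=f_0+rf_1\qquad\text{on }B_{\theta/3}^+ .$$

Here $f_1$ is holomorphic and bounded in $C^{3/2}$, with $\operatorname{Im}f_1=m$ on the real axis, and $f_0$ extends by reflection to an even holomorphic function. By (6.1), $f_0\to f_*$ with all derivatives on $B_{\theta/4}$. By Proposition 7.1 and compactness, $m\to J_1\circ f_*$ in $C^1([0,\theta/4])$. In particular,

$$f_0''(0)\to4,\qquad m'(0)\to\frac8{3\pi}.$$

By symmetry $f_1'(0)=im'(0)$. Hence

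$$f'(w)/r=f_0'(w)+ir\,m'(0)+O(r|w|^{1/2}).\tag{7.3}$$

The curve $f_P(w)=r+\frac12rf_0''(0)w^2+ir^2m'(0)w$ is the parabola $z^2=2R(\rho-r)$ with $R=r^3m'(0)^2/f_0''(0)$. This $R$ satisfies (7.2). If $s\le r^2$, then $|w|\lesssim r^{1/2}$, and (7.3) gives $f'=(1+O(r^{1/2}))f_P'$. So the tangent angles of the two curves differ by $O(r^{1/2})$, and their arclengths differ by a factor $1+O(r^{1/2})$. Since $s\Theta'(s)$ is bounded, (A1) holds with error $O(r^{1/2})$.

**Step 2: Condition (A2).** We show that $\vartheta/\alpha$ lies between two positive constants that do not depend on $K$, once $r_1$ is small.

For $0\le w\le\theta/4$ we have $\sin\vartheta=r^2m'/|f'|$ and, by (7.3),

$$|f'|=(1+o(1))\,r\,\Big|f_*'(w)+\frac{8ir}{3\pi}\Big| .$$

This also determines $s$ up to a factor $1+o(1)$, and the claim follows from the convergence of $m'$.

For $nr\le\rho\le1/8$, with $n=n(K)$ large, Corollary 5.3 gives $\frac12\le h'/\rho\le2$. Between these two ranges, Proposition 7.1 gives $\vartheta=(1+o(1))\,rJ_1'(\rho/r)$. Beyond $\rho=1/8$ we use (A3).

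So (A2) holds with an absolute constant $K_0$, which we take large enough for the initial drops as well. We fix $K=2K_0$.

**Step 3: Condition (A3).** For $s\le r^{1/2}$, (A2) gives $|\vartheta-s|\lesssim r/\ell$. For larger $s$ we follow a particle. The tip is itself a particle, so (3.5) and (4.1) give

$$|\dot s|\le\int_0^s|e_{\tau\tau}|\,ds'\lesssim L,\qquad|\dot\vartheta|=\tfrac12|\omega|\lesssim1/\ell .\tag{7.4}$$

By (4.8), since time zero $s$ has changed by $O(r)$ and $\vartheta$ by $O(r/\ell)$. Hence $|\vartheta-s|\lesssim r/\ell$ everywhere.

**Step 4: Condition (A4).** Fix a time $t$ and a boundary point, and let $d$ be one tenth of its scale in (A4). We follow this particle over $[\max(0,t-d),t]$. By (7.4) and $L(t')\le\log(1/t')$, its value of $\ell$ changes by $O(d\log(1/d))$. Relative to $\ell$, this tends to zero with $r_1$. The normal turns by $O(d/\ell)$.

We pass to the frame that translates with the particle, and divide lengths and time by $d$. Over the tangent plane at time $t$, the boundary contains a graph $g$ on $B_4$ with $\|g\|_{C^{1001+1/2}}\le C\delta$, where $C$ is absolute. By (4.1) and the curvature bound, $|g|+|u|+|p|\lesssim d/\ell$ in the new variables. If the interval starts at time zero, the full norm of $g$ at that time is $O(d/\ell)$.

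For small $r_1$, Lemma 2.2 now shows that the boundary is $(1001,C\delta^2)$-flat on the scale $d$. This holds at every point, and neighbouring points have comparable scales. So the boundary is $(1001,C'\delta^2)$-flat on the scale $10d$, with $C'$ absolute. We fix $\delta$ so small that Lemma 2.2 applies and $C'\delta\le1/2$. ∎

### 7.3 Proof of Theorem 1.1

**Step 1: Bounds of all orders.** Fix $k\ge3$ and $t_1>0$. For $t\ge t_1$ we have $\ell\ge t_1^3$, so the curvatures, $\nabla u$ and $p$ are bounded in terms of $t_1$. Choose $\delta'=\delta'(k)$ small and then $c=c(k,t_1)$ small.

We claim that an admissible solution is $(k,\delta')$-flat on the scale $c(t-t_1)$ for all $t>t_1$. By smoothness, this holds for $t$ close to $t_1$. As long as it holds, the argument of Step 4 above, with $d=c(t-t_1)/10$, improves $\delta'$ to $\delta'/2$. The claim follows by continuity. Thus admissible solutions are bounded in every $C^k$ away from $t=0$, uniformly in $r_0$.

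**Step 2: Existence.** The solution starting from (3.8) is admissible for a short time. Admissibility is closed in time, and by Proposition 7.2 it is open as long as $r<r_1$. If the solution is admissible on $[0,t_*)$, then by Step 1 it converges smoothly as $t\to t_*$. The limit is embedded by (A2) and (A3), so local existence continues the solution. Hence it exists and is admissible until $r=r_1$. For $r_0\le r_1/2$, this takes at least the time

$$T=\frac{r_1}{2\log(2/r_1)}.$$

Let $r_0\to0$. By Step 1, a subsequence converges on compact subintervals of $(0,T]$ to a smooth solution consisting of admissible drops. By (4.8), the approximations satisfy

$$t\le r(t)\le r_0+\int_0^t\log(1/t')\,dt' .$$

So $r(t)\to0$ as $t\to0$ for the limit. The convergence of $\partial\Omega_t$ to $\partial\Omega_\circ$ now follows from (A3) and (3.6). The volume is conserved, and therefore equals $|\Omega_\circ|$.

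**Step 3: Asymptotics.** All estimates are uniform in $r_0$ and pass to the limit. Assertion (iii) is Proposition 7.1. Assertion (ii) follows from (7.2) and the first line of (3.6). Inserting (7.2) into (4.2) gives

$$\dot r=\frac1{2\pi}\Big(\log\frac{36\pi^2}{r^2}-2\Big)+o(1),$$

which is the first formula in (i). It implies

$$\frac d{dt}\,\frac{\pi r}{\log(6\pi/r)}=1+o(1/L),\qquad\text{and hence}\qquad\pi r=t\Big(\log\frac{6\pi}r+o(1)\Big).$$

Taking logarithms gives $\log\frac1r=\log\frac1t-\log\log\frac1t+\log\pi+o(1)$. Substituting this back yields the second formula in (i). ∎

## A Appendix. Proofs of Subsection 2.3

*Proof of Lemma 2.1.* Extend $A$ to a full disc by higher order reflection, and cut it off. Decompose it into pieces $A_\lambda$, with $\lambda=2^kr$ and $k\ge0$. The first piece is supported in $|w|\le2r$, and the others in $\lambda/2\le|w|\le2\lambda$. The Cauchy transforms $C_\lambda=(\pi w)^{-1}*A_\lambda$ satisfy

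$$|\nabla^jC_\lambda|\lesssim\lambda^{\gamma+1}(\lambda+|w|)^{-1-j}\qquad(j\le n).$$

For $\lambda>r$, the function $C_\lambda$ is holomorphic in $B_{\lambda/2}$. We subtract from it the terms of its Taylor series at $0$ of degree less than $\gamma$. Let $A^\sharp$ be the sum of the resulting functions. Then $\bar\partial A^\sharp=A$ on $B_\theta^+$.

A piece with $\lambda\le4\langle w\rangle$ contributes to $|\nabla^jA^\sharp|$ at most a constant times

$$\lambda^{\gamma+1}\langle w\rangle^{-1-j}+\sum_{0\le m<\gamma}\lambda^{\gamma-m}\langle w\rangle^{m-j}.$$

A piece with $\lambda>4\langle w\rangle$ contributes at most $C\lambda^{\gamma-m}\langle w\rangle^{m-j}$, with $m=\lceil\gamma\rceil$. Since $\gamma>-1$ is not an integer, both geometric sums are $O(\langle w\rangle^{\gamma-j})$. ∎

*Proof of Lemma 2.2.* All constants in this proof depend only on $k$. By interpolation we can choose $\lambda\le\delta^2$ so small that $\|g\|_{C^{k-1/2}}\le\delta^2$. By (2.1), on a slightly smaller region,

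$$\|u\|_{C^{k-1/2}}+\|p\|_{C^{k-3/2}}\le C\delta .$$

We flatten the boundary by $x_3\mapsto x_3-g$. The transformed pair solves the Stokes equations in $\{x_3<0\}$ with traction $(\Delta g)e_3$, up to errors. These errors are $O(\delta^2)$, in $C^{k-5/2}$ for the momentum equation and in $C^{k-3/2}$ for the divergence and the traction.

Let $\chi$ be a cutoff in $B_4$ that equals one on $B_3$. Let $W$ be the harmonic extension of $\chi g$ to $\{x_3<0\}$. The pair

$$u^\flat=\tfrac12\big(x_3\nabla\partial_3W-\partial_3W\,e_3\big),\qquad p^\flat=\partial_3^2W$$

solves the flat problem with traction $\Delta(\chi g)e_3$. It satisfies $|u^\flat|\le C\delta^2$, and $u^\flat_3=-\frac12\Lambda(\chi g)$ on the boundary. By (2.1), $\|u-u^\flat\|_{C^{k-1/2}}\le C\delta^2$ near $B_2$. The kinematic condition therefore reads

$$\partial_tg+\tfrac12\Lambda(\chi g)=O(\delta^2)\qquad\text{in }C^{k-1/2}(B_2).$$

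Let $\chi_1$ be a cutoff in $B_2$ that equals one on $B_1$. The commutator $[\Lambda,\chi_1]$ has order zero. Hence $\tilde g=\chi_1g$ satisfies $\partial_t\tilde g+\frac12\Lambda\tilde g=O(\delta^2)$ in $C^{k-1/2}(\mathbb R^2)$. By Duhamel's formula, its Littlewood–Paley pieces at frequencies $2^j\ge1$ obey

$$\|\tilde g_j(0)\|_{L^\infty}\le Ce^{-c2^j|t_0|}\|\tilde g_j(t_0)\|_{L^\infty}+C2^{-j(k+1/2)}\delta^2 .$$

Under either hypothesis on $t_0$, the first term is also at most $C2^{-j(k+1/2)}\delta^2$. The low frequencies are bounded by $C\lambda$. This proves the lemma. ∎
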